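\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Backwards uniqueness from partial data]{Backwards uniqueness from partial data for mean curvature flow through conical and nondegenerate cylindrical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a mean curvature flow from a closed connected hypersurface in $\R^{n+1}$ whose singularities are compact, asymptotically conical or nondegenerate cylindrical. We show that if, at one positive time, it meets a second such flow in a set of positive $n$-dimensional measure, then the two flows have the same initial hypersurface. The flows may have disconnected and lost components in the meantime. In $\R^3$ the second flow can be any outermost flow, with no assumption on its singularities. In particular, the backwards uniqueness conjecture of Daniels-Holgate and Hershkovits holds as soon as one of the two initial surfaces is generic. The main step is a unique continuation theorem across a singular point.
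\end{abstract}

\maketitle

\section{Introduction}

A family of hypersurfaces in $\R^{n+1}$ is a mean curvature flow (MCF) if its normal velocity equals its mean curvature vector. As long as a compact flow is smooth, each time slice determines not only its future but also its past \cite{Hua,Kot}. Weak solutions continue the flow beyond singularities, where its future need no longer be unique. Daniels-Holgate and Hershkovits conjectured that, for surfaces, the past still is.

\begin{conjecture}[Backwards uniqueness in $\R^3$, \cite{DH}]\label{conj}
Let $M^1_t$ and $M^2_t$ be the outermost flows of two smooth closed connected surfaces in $\R^3$. If $M^1_{t_0}=M^2_{t_0}$ at some time $t_0$ before $M^1_t$ becomes extinct, then the flows agree on $[0,t_0]$.
\end{conjecture}

The main theorem of \cite{DH} gives this conclusion, in every dimension, when $t_0$ is the first singular time and both flows have only asymptotically conical singularities. Two further phenomena appear already for a dumbbell. The first is the neckpinch. The second is loss of information: once the neck has pinched, one bell may disappear before time $t_0$, and it then has to be recovered from the other bell alone. This paper deals with both.

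\bigskip

Throughout, $n\geq2$, and a \textbf{flow} is a unit-regular, cyclic, integral Brakke flow starting from a smooth closed connected embedded hypersurface. We identify a flow with its space-time support. Outermost and innermost flows are examples \cite{HW}.

Suppose that $(M_t-p)/\sqrt{T-t}$ converges, as $t\nearrow T$, to a cylinder $S^{n-k}(\mathsf r)\times\R^k$, where $1\leq k\leq n-1$ and $\mathsf r=\sqrt{2(n-k)}$. Put $\tau=-\log(T-t)$. By the normal form theorem of Sun and Xue \cite{SX}, in suitable orthonormal coordinates $z$ on $\R^k$ the graph function of the rescaled flow is, on compact sets,
\begin{equation}\label{normal}
V=\frac{q}{\tau}+o\Big(\frac1\tau\Big),\qquad q=\frac{\mathsf r}{4}\sum_{i=1}^{l}(z_i^2-2),
\end{equation}
for some $0\leq l\leq k$. The singularity is \textbf{nondegenerate} if $l=k$.

\begin{definition}[Tame singularity]
A singular point $(p,T)$ is \textbf{tame} if $(M_t-p)/\sqrt{T-t}$ converges as $t\nearrow T$, locally smoothly and with multiplicity one, to a properly embedded self-shrinker $\Sigma$, and one of the following holds.
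\begin{enumerate}[I.]
\item $\Sigma$ is compact.
\item $\Sigma$ is asymptotically conical (AC): as $\lambda\to0$, $\lambda\Sigma$ converges in $\R^{n+1}\setminus\{0\}$, locally smoothly and with multiplicity one, to a smooth cone.
\item $\Sigma$ is a cylinder and the singularity is nondegenerate.
\end{enumerate}
A flow is \textbf{tame up to time $t_0$} if all its singular points at times $t\leq t_0$ are tame.
\end{definition}

\begin{theorem}[Backwards uniqueness from partial data]\label{main}
Let $M^1_t$ and $M^2_t$ be flows in $\R^{n+1}$, let $t_0>0$, and suppose that $M^1_t$ is tame up to time $t_0$. Assume that either
\begin{enumerate}[(a)]
\item $M^2_t$ is also tame up to time $t_0$, or
\item $n=2$ and $M^2_t$ is an arbitrary outermost or innermost flow.
\end{enumerate}
If $\cH^n(M^1_{t_0}\cap M^2_{t_0})>0$, then $M^1_0=M^2_0$.
\end{theorem}

The two flows then agree until their first singular time, and for all time if both are outermost. Theorem \ref{main} extends the main theorem of \cite{DH} in four ways. It allows nondegenerate cylindrical singularities of every type. It replaces equality of the final slices by an overlap of positive measure. It goes through any number of singular times, including those at which components separate or vanish. In $\R^3$, finally, it restricts only one of the flows.

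Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite[Theorem 1 and Corollary 2]{DHS}, building on \cite{BK,CCMS}, proved that the flow of a generic closed surface in $\R^3$ has only spherical and nondegenerate cylindrical singularities. In particular, surfaces with a tame flow are $C^2$-dense.

\begin{corollary}[Backwards uniqueness of generic flows in $\R^3$]\label{generic}
Conjecture \ref{conj} holds whenever $M^1_t$ is tame up to time $t_0$. In particular it holds for generic $M^1_0$, for every $M^2_0$ and every $t_0$.
\end{corollary}

\begin{remark}[No new symmetries]
Let $M_t$ be tame up to time $t_0>0$ and let $\Phi$ be an isometry of $\R^{n+1}$. By Theorem \ref{main}, $\cH^n(M_{t_0}\cap\Phi(M_{t_0}))>0$ implies $\Phi(M_0)=M_0$. For instance, $M_{t_0}$ contains no open piece of a round sphere unless $M_0$ is a round sphere.
\end{remark}

The proof also shows that the flow is determined by its asymptotics on an arbitrarily small part of a singularity model.

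\begin{theorem}[Uniqueness from a piece of the core]\label{core_thm}
Let $M^1_t,M^2_t$ be flows with $M^1_t$ tame up to time $t_0$, and assume (a) or (b). Let $(p,t_0)$ be a singular point of $M^1_t$ with noncompact model $\Sigma$. Suppose that for some $\beta>0$, some open ball $U$ meeting $\Sigma$, and all $t<t_0$ close to $t_0$,
\[
\dist(x,M^2_t)\leq\exp\big(-(t_0-t)^{-\beta}\big)\qquad\text{for all }x\in M^1_t\cap(p+\sqrt{t_0-t}\,U).
\]
Then $M^1_0=M^2_0$.
\end{theorem}

\begin{remark}[What remains open]
We do not prove Conjecture \ref{conj} in full. The remaining case is that in which \emph{each} of the two flows has a degenerate cylindrical singularity, or a non-cylindrical tangent flow with a cylindrical end.
\end{remark}

\subsection{Comparison to previous works}
The closest results are \cite{DH} and \cite[Theorem 3]{DHS}. The latter is a uniqueness theorem for the conjugate linearized equation on the time interval \emph{following} a nondegenerate cylindrical singularity, for solutions that vanish on the whole regular part of the singular slice. Both results start from vanishing on an entire slice. Here vanishing is known on one side of a singular point only, and must be proved on the other sides, where the two flows are not even known to be close. Theorem \ref{core_thm} should be compared with the conditional uniqueness theorems of \cite{DH} for AC singularities and of \cite{DH2} for compact ones, which assume closeness of the entire hypersurfaces.

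From \cite{DH} we take the division of the proof into a rate of convergence and a conditional uniqueness statement. The idea of combining a weight $\exp(\alpha t^{-\beta})$, in the spirit of Lees and Protter \cite{LP}, with a Gaussian is also from there. Our weight on an end is a variant of those in \cite{ESS,Wa,DH}. The weight that crosses the core is of Fursikov--Imanuvilov type \cite{FI}, adapted to a region of unbounded size. The passage from fast vanishing at a point to decay like $e^{-c/t}$ nearby follows the method of Escauriaza and Fern\'andez \cite{EF} (see also \cite{Po}), which we apply at a singular point. This requires an almost self-similarity estimate, Proposition \ref{structure}. A related almost conicality estimate after the singular time is proved in \cite{DHS}.

\subsection{Proof outline}\label{outline}
Let $M^1_t$ be tame up to time $t_0$ and let $M^2_t$ satisfy (a) or (b). Fix $T\in(0,t_0]$ and reverse time:
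\[
M_t:=M^1_{T-t},\qquad N_t:=M^2_{T-t}.
\]
Write $\cM,\cN$ for the space-time tracks of these backwards flows for small $t\geq0$. We will see in Section \ref{prelim} that $M_0$ has finitely many singular points, that $M_t$ is smooth for small $t>0$, and that the normal trajectory through $(x,t)\in\cM$ ends at a point $\pi(x,t)\in M_0$ which depends continuously on $(x,t)$. Components that vanish at compact singularities play no role. We delete them from $\cM$, together with their limit points.

We say that $\cN$ is \textbf{graphical} over a part of $\cM$ if, for each $(x,t)$ in that part, the normal line at $x$ contains a unique point $x+u(x,t)\nu$ of $N_t$ nearest to $x$, this point is regular for $\cN$, and $u$ is smooth. Let $G$ be the set of $p\in M_0$ such that, in some neighbourhood of $(p,0)$ and for $t>0$, the flow $\cN$ is graphical over $\cM$ and
\begin{equation}\label{Gdef}
|u|+|\nabla u|+|\nabla^2u|\leq e^{-c/t}\qquad\text{for some }c>0.
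\end{equation}
The set $G$ is open in $M_0$, and $G\subseteq N_0$.

\begin{theorem}[Rate of convergence]\label{rate}
The set $G$ is closed, and it contains $\cH^n$-almost every point of $M_0\cap N_0$.
\end{theorem}

\begin{theorem}[Conditional uniqueness]\label{cond}
Let $K_t$ be the flow of a union of components of $M_t$, and suppose that $\pi(K_t)\subseteq G$. Then $K_t\subseteq N_t$ for all small $t>0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} (Backwards uniqueness from partial data)]
Put $\mathcal A(t)=\cH^n(M^1_t\cap M^2_t)$ and fix $T\in(0,t_0]$. By Theorem \ref{rate}, $K_t=\{x\in M_t:\pi(x,t)\in G\}$ is a union of components of $M_t$. Its area is nondecreasing in $t$, and as $t\to0$ it converges smoothly to $G$ away from finitely many points. Hence Theorems \ref{cond} and \ref{rate} give
\begin{equation}\label{left}
\mathcal A(T-t)\geq\cH^n(K_t)\geq\cH^n(G)=\mathcal A(T)\qquad\text{for all small }t>0.
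\end{equation}
We also have
\begin{equation}\label{right}
\mathcal A(T)\geq\limsup_{t\searrow T}\mathcal A(t).
\end{equation}
Indeed, the supports are compact, so $M^1_t\cap M^2_t$ eventually lies in any given neighbourhood of $M^1_T\cap M^2_T$. Moreover $M^1_t\to M^1_T$ smoothly away from finitely many points, and a ball of radius $r$ contains area at most $Cr^n$.

Let $T$ be the infimum of the times $t$ such that $\mathcal A\geq\mathcal A(t_0)$ on $[t,t_0]$. By \eqref{right} and \eqref{left}, $T=0$. For small $t>0$, the hypersurfaces $M^1_t$ and $M^2_t$ are therefore closed, connected, real analytic, and meet in positive measure. So they are equal, and we let $t\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
We may assume $t_0>0$. If $M^1_{t_0}$ had no regular point it would be finite, and comparison with small spheres would show that the flow is empty after $t_0$. So $\cH^2(M^1_{t_0})>0$, and Theorem \ref{main}(b) applies.
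\end{proof}

Most of the work goes into showing that $G$ contains every singular point in its closure. Place that point at the origin. Then $G$ contains a component $E$ of a punctured neighbourhood of $0$ in $M_0$. We first show that $\cN$ is graphical on the side of $E$, down to the scale $|x|\sim\sqrt t$. Smallness of $u$ is then transported in four steps:
\begin{enumerate}[(1)]
\item inwards along $E$, down to $|x|=t^{1/2-\eta}$, with a rate $\exp(-t^{-1/5})$ that does not depend on $\eta>0$;
\item from there to $|x|\sim\sqrt t$;
\item across the core and out along all the ends, up to $|x|=t^{1/2-\eta'}$;
\item to a ball of fixed size, where the rate improves to $e^{-c/t}$.
\end{enumerate}
Steps (2) and (3) lose a fixed power of $t^{-\eta}$, respectively $t^{-\eta'}$, in the exponent. This is affordable because $\eta$ and $\eta'$ can be taken as small as we like.

\subsection{Organization}
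Section \ref{prelim} describes the geometry of the two flows. Section \ref{sec_cond} proves the Carleman inequality used throughout, and Theorem \ref{cond}. Section \ref{sec_rate} proves Theorems \ref{rate} and \ref{core_thm}.

\section{Preliminaries}\label{prelim}

From now on $t$ is backwards time, as in Section \ref{outline}. We use the following standard facts. Flows have bounded area ratios and obey Huisken's monotonicity formula \cite{Hui}. The Gaussian density is at least one on the support, is zero elsewhere, and is upper semicontinuous under Brakke convergence. Limits of unit-regular cyclic flows are unit-regular and cyclic, and the convergence is smooth near any point where the limit has density one \cite{Wh,Wh2,SW}. We call this last fact \emph{local regularity}. A time slice is real analytic near each regular point after the initial time \cite{Fr}. Smooth properly embedded self-shrinkers are analytic and connected, so two of them that share an open piece are equal.

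We parametrize the smooth part of $\cM$ by normal trajectories, with signs such that
\[
\partial_tx=H\nu,\qquad\partial_tg=2HA,\qquad\partial_t\,d\mu=H^2d\mu .
\]
The symbols $\nabla$, $\Hess$ and $\Delta$ refer to $M_t$, and $\iint$ denotes integration against $d\mu\,dt$. Put
\[
L=\partial_t+\Delta,\qquad y=x/\sqrt t,\qquad f=|x|^2,\qquad J=\ip x\nu-2tH .
\]
The function $J$ vanishes on flows that shrink self-similarly to $(0,0)$. The usual evolution equations give
\begin{equation}\label{ident}
LJ=-|A|^2J,\qquad\Hess f=2g-2\ip x\nu A,\qquad\partial_tf=2H\ip x\nu=2n-\Delta f .
\end{equation}

\subsection{Analytic structure of tame singularities}
Consider a tame singularity at $(0,0)$ with noncompact model $\Sigma$. Near it, define the scale $\sigma=\sigma(x,t)$ by
\[
\sigma^2=t+|x|^2\quad\text{(AC case)},\qquad\sigma^2=t+\frac{|x|^2}{4|\log|x||}\quad\text{(cylindrical case)}.
\]
In both cases $t\leq\sigma^2\leq t+|x|^2$. Besides \eqref{normal}, we need the following part of the normal form theorems.

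\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{SX}}; see also \cite{SWX}]\label{SXthm}
At a nondegenerate cylindrical singularity, for every $K>0$ and all large $\tau=|\log t|$, the set $(M_t/\sqrt t)\cap B(0,K\sqrt\tau)$ is the graph of a function $V$ over a domain in $\Sigma$. On this domain, for every $\vartheta\in(0,1)$ and as $\tau\to\infty$,
\[
\Big\|V-\frac q\tau\Big\|_{L^2(e^{-|y|^2/4})}=O(\tau^{-1-\vartheta}),\qquad\sup\Big|\mathsf r+V-\mathsf r\sqrt{1+\frac{|z|^2}{2\tau}}\Big|\to0 .
\]
\end{theorem}

The next lemma applies to any flow with such a singularity, and so also to $\cN$ when it has one. Compare \cite{CS,SWX}.

\begin{lemma}[Blow-ups at the scale $\sigma$]\label{blowup}
In the AC case, $\lambda^{-1}M_{\lambda^2t}$ converges to $\sqrt t\,\Sigma$ as $\lambda\to0$, locally smoothly on $\{t\geq0\}\setminus\{(0,0)\}$. Here the slice at $t=0$ is the asymptotic cone.

In the cylindrical case, let $(x_i,t_i)\to(0,0)$ with $t_i\geq0$ and $\sigma_i=\sigma(x_i,t_i)>0$. Suppose that $(x_i,t_i)\in\cM$, or that $x_i$ lies on the axis $\R^k$. Let $z_i$ be the projection of $x_i$ to the axis, and pass to a subsequence along which $\sigma(x_i,0)^2/\sigma_i^2\to a\in[0,1]$. Then $|x_i-z_i|=O(\sigma_i)$, and
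\begin{equation}\label{cyl_lim}
\sigma_i^{-1}(M_{\sigma_i^2t}-z_i)\to\sqrt{t+a}\;\Sigma
\end{equation}
locally smoothly on $\{t\geq0,\ t+a>0\}$.
\end{lemma}

\begin{proof}
In the AC case the limit has density at most one at each $(x,0)$ with $x\neq0$, so local regularity applies.

In the cylindrical case fix $t>0$ and put $t_i'=\sigma_i^2t$. Then $|x_i|^2/(2\sigma_i^2|\log t_i'|)\to a$. Indeed, where $|x_i|\geq\sigma_i$ we have $\log|x_i|/\log\sigma_i\to1$, and where $|x_i|\leq\sigma_i$ both this ratio and $\sigma(x_i,0)^2/\sigma_i^2$ tend to zero. So for some $K$ and every $\Lambda$, the ball $B(x_i,\Lambda\sigma_i)$ eventually lies in the region described by Theorem \ref{SXthm} at time $t_i'$. If $|x_i-z_i|/\sigma_i$ were unbounded, a subsequence of the rescalings about $x_i$ would converge to a flow that is empty for all $t>0$. This contradicts the density lower bound at $(x_i,t_i)$. Theorem \ref{SXthm} now identifies the limit in \eqref{cyl_lim}, with multiplicity one, for $t>0$. Local regularity gives the smooth convergence.
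\end{proof}

At a compact singularity a whole component shrinks to a point, and no other part of the flow comes near that point. So each point of $M_0$ has a neighbourhood in $\{t\geq0\}$ containing no other singular point. By compactness, $M_0$ has finitely many singular points and $M_t$ is smooth for $0<t\leq t_1$. By Lemma \ref{blowup},
\begin{equation}\label{typeI}
|\nabla^jA|\leq C_jt^{-(1+j)/2}\quad\text{on }M_t,\qquad\text{and hence}\qquad|\pi(x,t)-x|\leq C\sqrt t .
\end{equation}
The trajectories converge uniformly, so $\pi$ is continuous. We decrease $t_1$ when needed.

\begin{proposition}[Almost self-similarity]\label{structure}
Let $(0,0)$ be a singular point of $\cM$ with noncompact model. There are $r_0>0$ and $R_0<\infty$ such that the following hold on $\cM\cap\{|x|\leq r_0\}\setminus\{(0,0)\}$, where $o(1)$ refers to $(x,t)\to(0,0)$.
\begin{enumerate}
\item $|\nabla^jA|\leq C_j\sigma^{-1-j}$. In the cylindrical case, $\sigma^2|A|^2=\frac12+o(1)$ and $2\sigma^2HA\leq(1+o(1))g$.
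\item $\sigma^{-1}|J|+|\nabla J|+\sigma|\partial_tJ|=o(1)$. In particular $|J||A|=o(1)$.
\item $|\Hess f|+|\partial_tf|+\sigma|\nabla\partial_tf|+\sigma^2|\partial_t^2f|\leq C$.
\item $|x^\top|\geq|x|/2$ wherever $|x|\geq R_0\sqrt t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (1) follows from Lemma \ref{blowup}. Items (3) and (4) follow from (1), (2), \eqref{ident} and $\ip x\nu=J+2tH$. By interior estimates for $LJ=-|A|^2J$ at the scale $\sigma$, item (2) reduces to $J=o(\sigma)$. In the AC case this holds because the limit in Lemma \ref{blowup} is self-similar.

In the cylindrical case we first claim that, on all of $M_t$,
\begin{equation}\label{J1}
|J|\leq C\sqrt t\,\tau^{-3/2}e^{|y|^2/8},\qquad\tau=|\log t| .
\end{equation}
For $|y|\geq\sqrt\tau$ this follows from $|J|\leq|x|+C\sqrt t$. For $|y|\leq2\sqrt\tau$, all spatial derivatives of $V$ are bounded, by Lemma \ref{blowup}. Take $\vartheta=3/4$ in Theorem \ref{SXthm} and interpolate on unit balls with exponent $6/7$. For $|y|\leq\sqrt\tau$, this bounds $V-q/\tau$ and its first two derivatives by $C\tau^{-3/2}e^{|y|^2/9}$. Now $J/\sqrt t$ is a smooth function of $(V,\nabla V,\nabla^2V)$ with coefficients of size $O(1+|y|)$. It vanishes at $V=0$, and its linearization there, $2\Delta_\Sigma-z\cdot\nabla+2$, annihilates $q$. Thus
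\[
|J|/\sqrt t\leq C(1+|y|)\big(\tau^{-3/2}e^{|y|^2/9}+\tau^{-2}(1+|y|)^4\big),
\]
which proves \eqref{J1}.

We propagate this bound with the heat kernel, as is customary for semilinear blow-up \cite{HV}. Take $r_0$ and $t_1$ so small that $\sigma^2|A|^2\leq3/4$ for $|x|\leq r_0$. Fix $(\bar x,\bar t)\in\cM\setminus\{(0,0)\}$ near the origin, and put $\bar\sigma=\sigma(\bar x,\bar t)$ and $s=\bar t+|\bar x|^2$. Then $1\leq s/\bar\sigma^2\leq C|\log s|$. For $\bar t<t\leq s$ let
\[
I(t)=\int_{M_t}|J|\Phi,\qquad\Phi=(4\pi(t-\bar t))^{-n/2}e^{-|x-\bar x|^2/4(t-\bar t)} .
\]
The weighted monotonicity formula gives $-I'\leq\int|A|^2|J|\Phi$, and $I(t)\to|J(\bar x,\bar t)|$ as $t\searrow\bar t$. By \eqref{J1} and the area bounds, $I(s)\leq C\sqrt s\,|\log s|^{-3/2}$.

We have $|A|^2\leq3/(4t)$ for $t\geq\bar\sigma^2$, and $|A|^2\leq6/\bar\sigma^2$ for $\bar t<t<\bar\sigma^2$, except possibly on the two sets
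\[
\{|x|\geq r_0\}\qquad\text{and}\qquad\{|x|\leq|\bar x|/2,\ t<\bar\sigma^2\}.
\]
On these we use $|A|^2\leq C/(t-\bar t)$. The first contributes at most $Ce^{-c/s}$ to $\iint|A|^2|J|\Phi$. On the second, $|J|\leq C\sqrt s$ and $\xi:=|\bar x|^2/(t-\bar t)\geq4|\log|\bar x||$. So it contributes at most
\[
C\sqrt s\int_{4|\log|\bar x||}^\infty e^{-\xi/32}\,\frac{d\xi}{\xi}\leq Cs^{9/16}.
\]
Gronwall's inequality now gives
\[
\frac{|J(\bar x,\bar t)|}{\bar\sigma}\leq C\Big(\frac s{\bar\sigma^2}\Big)^{3/4}\frac{\sqrt s}{\bar\sigma}\,|\log s|^{-3/2}\leq C|\log s|^{-1/4}.\qedhere
\]
\end{proof}

\subsection{The second flow}
We call $\cN$ \textbf{$\varepsilon$-graphical at scale $\ell$} over a part of $\cM$ if it is graphical there and $\sum_{j=0}^3\ell^{j-1}|\nabla^ju|\leq\varepsilon$. The function $u$ solves a quasilinear equation whose coefficients depend on $A$ and $\nabla A$, and whose linearization is $L+|A|^2$. The remainder is at least quadratic and is affine in $\nabla^2u$, so each of its terms contains a factor $u$ or $\nabla u$. Hence, if $\ell|A|+\ell^2|\nabla A|\leq C$ and $\varepsilon$ is small,
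\begin{equation}\label{graph_eq}
|Lu|\leq C\ell^{-2}|u|+C\varepsilon\ell^{-1}|\nabla u| .
\end{equation}

\begin{remark}[From integral to pointwise bounds]\label{interp}
We always have $\ell\geq\sqrt t$, so $\partial_tu$ and $\nabla^ju$, $j\leq3$, are bounded by powers of $1/t$. By interpolation, if $\iint u^2\leq\delta\leq1$ on a parabolic neighbourhood of $(x,t)$ of size comparable to $\sqrt t$, then $|\nabla^ju(x,t)|\leq t^{-C}\delta^{1/C}$ for $j\leq2$.
\end{remark}

Under either (a) or (b), every tangent flow of $\cN$ at time $0$ is $\sqrt t\,\Sigma'$ with multiplicity one, for a smooth properly embedded shrinker $\Sigma'$. Away from the origin, its slice at $t=0$ is a disjoint union of smooth cones, each the asymptotic cone of an end of $\Sigma'$, and a set of dimension at most $n-1$. In case (a) this is clear. In case (b) it is the content of \cite[Theorems 1.1, 1.2 and 1.10]{BK}, which build on \cite{Wa2}: $\Sigma'$ has finitely many ends, each smoothly asymptotic to a cone or to a round cylinder about a ray, and these cones and rays are disjoint away from the origin. In particular, in case (b),
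\begin{equation}\label{density}
\text{a tangent flow of $\cN$ has density at most $\Theta_1$ at each $(x,0)$ with $x\neq0$,}
\end{equation}
where $\Theta_1$ is the entropy of $S^1\times\R$.

\begin{lemma}[Recognizing a tangent flow]\label{recognize}
Let $\Sigma$ be a hyperplane or an AC shrinker, with asymptotic cone $\mathcal C$. Suppose that $\sqrt t\,\Sigma'$ is the tangent flow of $\cN$ at $(0,0)$ along scales $\lambda_i\to0$, and that the sets $\lambda_i^{-1}N_0$ accumulate at every point of a nonempty open subset of $\mathcal C\setminus\{0\}$. Then $\Sigma'=\Sigma$.
\end{lemma}

\begin{proof}
By upper semicontinuity of the density, that open set lies in the final slice of the tangent flow. So $\mathcal C$ shares an open piece with the asymptotic cone of an end of $\Sigma'$. Both cones are analytic away from $0$, being time slices of smooth flows, so they share a component. By \cite[Theorem 1.1]{Wa}, two self-shrinking ends asymptotic to the same smooth cone coincide outside a ball. Hence $\Sigma'=\Sigma$.
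\end{proof}

Let $(0,0)$ be a singular point of $\cM$ with noncompact model, and let $E$ be a component of $M_0\cap B(0,r_0)\setminus\{0\}$. For large $R$ and for $r\leq r_0/4$, put
\[
\cE=\cE_{R,r}=\{(x,t)\in\cM:\ R\sqrt t<|x|<r,\ \pi(x,t)\in E\}.
\]
By \eqref{typeI}, $\cE$ is open and closed in $\cM\cap\{R\sqrt t<|x|<r\}$. By Proposition \ref{structure}(4), $|x|$ has no critical points there. Hence $E$ meets every sphere about $0$ of radius less than $r_0$, and for small $t$ the slice of $\cE$ meets every such sphere of radius in $(R\sqrt t,r)$.

\begin{theorem}[Graphicality along an end]\label{graphical}
Suppose that $\cN$ is regular, and $N_0=M_0$, near each point of $E$. Then for every $\varepsilon>0$ there are $R$ and $r$ such that $\cN$ is $\varepsilon$-graphical at scale $\sigma$ over $\cE_{R,r}$.
\end{theorem}

\begin{proof}
If $\cN$ has a tame singularity at $(0,0)$ with the same model $\Sigma$, the assertion follows by applying Lemma \ref{blowup} to both flows.

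Suppose that $\Sigma$ is AC. For any $\lambda_i\to0$, a subsequence of $\lambda_i^{-1}E$ accumulates on an open subset of the asymptotic cone. By Lemma \ref{recognize}, all tangent flows of $\cN$ at $(0,0)$ equal $\sqrt t\,\Sigma$, and we are done.

Suppose that $\Sigma$ is a cylinder and (a) holds. Along $E\subseteq N_0$ we have $|x||A|\to\infty$ as $x\to0$. So $(0,0)$ is neither a regular point of $\cN$, nor a compact or AC singularity. It is therefore a nondegenerate cylindrical singularity, with some model $\Sigma'$. Applying Lemma \ref{blowup} to both flows at points of $E$ shows that a translate of $\Sigma$ lies in $\Sigma'$. Hence $\Sigma'=\Sigma$, and we are done again.

Finally, suppose that $\Sigma$ is a cylinder and (b) holds. By Lemma \ref{blowup}, $E$ lies within distance $O(\sigma)=o(|x|)$ of one half of the axis. Being connected, it projects onto a set that contains an initial segment of that half. Take any sequence $(x_i,t_i)\to(0,0)$ in $\cM$ with $\pi(x_i,t_i)\in E$ and $t_i/|x_i|^2\to0$, and use the notation of Lemma \ref{blowup}. Let $\cN_\infty$ be a subsequential limit of $\sigma_i^{-1}(N_{\sigma_i^2t}-z_i)$. By local regularity, it is enough to show that $\cN_\infty$ equals $\sqrt{t+a}\,\Sigma$ for $t>0$.

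We have $\sigma_i/|x_i|\to0$. Along a subsequence, $z_i/|x_i|$ converges to a unit vector $\omega$, and the rescalings of $\cN$ about $(0,0)$ by $|x_i|^{-1}$ converge to a tangent flow. By monotonicity, the entropy of $\cN_\infty$ is at most the density of this tangent flow at $(\omega,0)$. By \eqref{density}, it is at most $\Theta_1$.

Fix a point $z$ on the axis, and put $z_i'=z_i+\sigma_iz$ and $\sigma_i'=\sigma(z_i',0)$. Then $(\sigma_i'/\sigma_i)^2\to a$, and $(M_0-z_i')/\sigma_i'\to\Sigma$ by Lemma \ref{blowup}. For large $i$, some point of $E$ projects to $z_i'$, and it lies within $O(\sigma_i')$ of $z_i'$. Since $\Sigma$ is connected, $(E-z_i')/\sigma_i'\to\Sigma$ as well. Thus the Gaussian area of $N_0$ with centre $z_i'$ and scale $\sigma_i'$ is at least $\Theta_1-o(1)$. By monotonicity, the Gaussian density ratios of $\cN_\infty$ centred at $(z,-a)$ are at least $\Theta_1$ for all $t>0$, and hence equal to $\Theta_1$. So for $t>0$ the flow $\cN_\infty$ is self-similar about $(z,-a)$, for every $z$ on the axis.

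By \cite[Theorem 1.2]{CHH}, an ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ of entropy at most $\Theta_1$ is a plane, a round sphere, a round cylinder, a bowl or an ancient oval. Among these, only $\sqrt{t+a}\,\Sigma$ has the property just established.
\end{proof}

\section{A conditional backwards uniqueness theorem}\label{sec_cond}

All our weighted estimates are instances of one inequality. It comes from the classical splitting of a conjugated operator into its symmetric and antisymmetric parts. For smooth functions $\psi$ and $m$ on an open set $\Omega\subseteq\cM\cap\{0<t<t_1\}$, put
\[
X=\partial_t-2\nabla\psi\cdot\nabla,\qquad Q=|\nabla\psi|^2-\psi_t,\qquad W=-XQ-mQ .
\]
Written out,
\begin{equation}\label{W}
W=\psi_{tt}+m\psi_t-\partial_t|\nabla\psi|^2-2\nabla\psi\cdot\nabla\psi_t+4\Hess\psi(\nabla\psi,\nabla\psi)-m|\nabla\psi|^2 .
\end{equation}

\begin{theorem}[Carleman inequality]\label{carleman}
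Given $c\in(0,1]$ and $C_0<\infty$, there is $K=K(n,c,C_0)$ for which the following holds. Let $\theta>0$ and $u$ be smooth functions on $\Omega$, and suppose that
\begin{gather}
\theta|A|^2+\theta|\nabla A|\leq C_0,\qquad|Lu|\leq\frac{C_0}{\theta}|u|+\frac c{4\sqrt\theta}|\nabla u|,\tag{C0}\label{C0}\\
mg+4\Hess\psi-2HA\geq\frac c\theta\,g,\tag{C1}\label{C1}\\
W\geq\frac c\theta|\nabla\psi|^2+KZ,\qquad Z:=\theta^{-2}+m^2+\theta|\nabla m|^2+\theta|\nabla\Delta\psi|^2.\tag{C2}\label{C2}
\end{gather}
Then every $\chi\in C_c^\infty(\Omega)$ satisfies
\begin{equation}\label{carl}
\iint e^{2\psi}\frac{\chi^2u^2}{\theta^2}\leq K\iint e^{2\psi}\Big((L\chi)^2u^2+|\nabla\chi|^2\Big(|\nabla u|^2+\frac{u^2}\theta\Big)\Big).
\end{equation}
\end{theorem}

\begin{proof}
Put $w=\chi u$, $v=e^\psi w$ and $D=H^2-2\Delta\psi$. The function $D$ is the divergence of $X$ with respect to $d\mu\,dt$, so $\iint(X\phi+D\phi)=0$ for every compactly supported $\phi$. We have
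\[
e^\psi Lw=Sv+Bv+\tfrac12(m-H^2)v,\qquad Sv=\Delta v+Qv,\qquad Bv=Xv+\tfrac12(D-m)v .
\]
Integration by parts gives $2\iint Qv\,Bv=\iint Wv^2$. Since $\partial_tg=2HA$,
\[
2\nabla v\cdot\nabla(Xv)=X|\nabla v|^2+(2HA-4\Hess\psi)(\nabla v,\nabla v),
\]
and therefore
\[
2\iint\Delta v\,Bv=\iint(mg+4\Hess\psi-2HA)(\nabla v,\nabla v)-v\,\nabla(D-m)\cdot\nabla v .
\]
Add the two identities and use
\[
2Sv\,Bv\leq\tfrac12(Sv+Bv)^2\leq e^{2\psi}(Lw)^2+\tfrac14(m-H^2)^2v^2 .
\]
By \eqref{C1} and Young's inequality,
\[
\iint\frac c{2\theta}|\nabla v|^2+\Big(W-\frac\theta{2c}|\nabla(D-m)|^2-\frac{(m-H^2)^2}4\Big)v^2\leq\iint e^{2\psi}(Lw)^2 .
\]
By \eqref{C0}, the two terms subtracted from $W$ add up to at most $KZ/2$ if $K$ is large. Using \eqref{C2} and $e^{2\psi}|\nabla w|^2\leq2|\nabla v|^2+2|\nabla\psi|^2v^2$, we obtain
\[
\iint e^{2\psi}\Big(\frac c{4\theta}|\nabla w|^2+\frac K{2\theta^2}w^2\Big)\leq\iint e^{2\psi}(Lw)^2 .
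\]
Finally, \eqref{C0} gives
\[
(Lw)^2\leq\frac{3C_0^2}{\theta^2}w^2+\frac{3c^2}{16\theta}|\nabla w|^2+3\Big(|L\chi||u|+2|\nabla\chi||\nabla u|+\frac{|\nabla\chi||u|}{\sqrt\theta}\Big)^2,
\]
and the first two terms can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cond} (Conditional uniqueness)]
By compactness, \eqref{Gdef} holds on all of $K_t$ for small $t$, with a single constant. By \eqref{typeI} and \eqref{graph_eq} with $\ell=\sqrt t$, condition \eqref{C0} holds for small $t$ with $\theta=t$ and $c=1/8$.

Let $p_1,\dots,p_N$ be the singular points in $\pi(K_t)$. By Proposition \ref{structure}(1), there is $R$ such that $2tHA\leq\frac54g$ on $K_t$ outside the balls $B(p_i,R\sqrt t)$, for small $t$. Let $F$ be smooth, concave and nondecreasing, with $F(\xi)=\xi$ for $\xi\leq R^2$ and $F$ constant for $\xi\geq4R^2$. For $\alpha\geq1$ take
\[
\psi=\alpha t^{-3/4}-\frac18\sum_iF\Big(\frac{|x-p_i|^2}t\Big),\qquad m=\frac3{2t}.
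\]
Outside the balls $B(p_i,2R\sqrt t)$, which are disjoint for small $t$, condition \eqref{C1} is clear. Inside one of them, take $p_i$ as the origin. Then \eqref{ident}, $F''\leq0$ and $0\leq F'\leq1$ give
\[
t(mg+4\Hess\psi-2HA)\geq\big(\tfrac32-F'\big)g+F'JA-(1-F')\,2tHA\geq\big(\tfrac14-o(1)\big)g .
\]
So \eqref{C1} holds there too. By \eqref{typeI}, the sum in $\psi$ obeys scale invariant derivative bounds. Hence
\[
W=\tfrac3{16}\alpha t^{-11/4}+O(t^{-2}),\qquad\frac{|\nabla\psi|^2}{t}+Z=O(t^{-2}),
\]
with error terms independent of $\alpha$. Thus \eqref{C0}--\eqref{C2} hold for $0<t<t_2$, where $t_2$ does not depend on $\alpha$.

Apply \eqref{carl} with a cutoff $\chi(t)$ that equals $1$ for $t\leq t_2/2$ and vanishes near $t_2$. No cutoff is needed at $t=0$, since its contribution would vanish in the limit by \eqref{Gdef}. We get
\[
e^{2\alpha(t_2/4)^{-3/4}}\int_0^{t_2/4}\!\!\int_{K_t}u^2\leq Ce^{2\alpha(t_2/2)^{-3/4}} .
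\]
Letting $\alpha\to\infty$ shows that $u=0$ on $K_t$ for $t\leq t_2/4$.
\end{proof}

\section{Propagation of the rate of convergence}\label{sec_rate}

\subsection{A weight for vanishing final data}
Let $\delta\in(0,1]$ be fixed and let $s$ be small. On a set $\Omega\subseteq\cM\cap\{0<t<s\}$, consider
\begin{equation}\label{weight}
\psi=h(t)b,\qquad h(t)=\frac{\delta(s-t)^2}{s^3},\qquad m=\frac1{2s},\qquad\theta=s,\qquad c=\frac14,
\end{equation}
where $b$ is a function of the position $x$ with $0<b\leq1$. Since $h''+mh'\geq\delta s^{-3}$ and $-4hh'\geq8h^2/s$, formula \eqref{W} gives
\begin{gather}
W\geq\frac{\delta b}{s^3}+\frac7s|\nabla\psi|^2+4\Hess\psi(\nabla\psi,\nabla\psi)-\mathcal R,\label{Whb}\\
\mathcal R=C\delta\big(s^{-2}|b_t|+s^{-1}|b_{tt}|\big)+Ch^2\big(|A|^2|\nabla b|^2+|\nabla b||\nabla b_t|\big).\notag
\end{gather}

\begin{lemma}\label{final_data}
Suppose that \eqref{C0}--\eqref{C2} hold for \eqref{weight}, that $|u|+|\nabla u|\leq1$, and that $u=O(t)$ on $\Omega$. Let $\chi_1$ be a cutoff on $\cM\cap\{0<t<s\}$, supported in $\Omega$, with $|L\chi_1|+|\nabla\chi_1|\leq s^{-C}$. Let $b_0>0$, and suppose that wherever $\chi_1$ is not locally constant, either $b\leq b_0$ or $|u|+|\nabla u|\leq e^{-\delta/s}$. Then
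\[
\iint_{\{\chi_1=1,\ b\geq8b_0,\ t\leq s/2\}}u^2\leq s^{-C'}e^{-2\delta b_0/s}.
\]
\end{lemma}

\begin{proof}
Use \eqref{carl} with $\chi=\chi_1\chi_2(t)$, where $\chi_2$ is supported in $(t',s)$ and equals $1$ on $[2t',s-s^{3/2}]$. Since $u=O(t)$, the contribution of $\{t\leq2t'\}$ tends to zero as $t'\to0$. For $t\geq s-s^{3/2}$ we have $\psi\leq1$, and everywhere $\psi\leq\delta b/s$. So the right-hand side of \eqref{carl} is at most $s^{-C'}e^{2\delta b_0/s}$. On the domain in the statement, $\psi\geq2\delta b_0/s$.
\end{proof}

\subsection{Rate of convergence at smooth points}
The decay estimate in the next proof is known (\cite{EF}; see \cite[Section 4.1]{DH}). We derive it from Lemma \ref{final_data} for completeness.

\begin{proposition}\label{smooth}
The set $G$ contains almost every point of $M_0\cap N_0$, and its intersection with the regular part of $M_0$ is closed in that regular part. Near each point of this intersection, $\cN$ is regular and $N_0=M_0$.
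\end{proposition}

\begin{proof}
Let $p$ be a regular point of $M_0$, say $p=0$. Suppose that the dilations of $M_0\cap N_0$ about $p$ accumulate, along every sequence of scales tending to zero, on a half-space of $T_pM_0$. We claim that $p\in G$. By Lemma \ref{recognize}, $\cN$ has density one at $(p,0)$ and so is regular there. If $M_0$ and $N_0$ did not coincide near $p$, their intersection would be the zero set of a nontrivial analytic function on $M_0$. Its dilations could then accumulate only on the zero set of the leading Taylor polynomial. So $M_0=N_0$ near $p$.

For some $r\leq1$ and all small $t$, the flow $\cN$ is therefore graphical over $\cM\cap\{|x|\leq r\}$, with $u$ and its spatial derivatives of size $O(t)$. In \eqref{weight} take $b=r^2-|x|^2$ and $\Omega=\{b>r^2/32,\ 0<t<s\}$. Choose $\delta$ so that $|\Hess\psi|\leq1/(32s)$. For small $s$, conditions \eqref{C0} and \eqref{C1} hold. So does \eqref{C2}, by \eqref{Whb}, because $\mathcal R+Z=O(s^{-2})$. Lemma \ref{final_data} with $b_0=r^2/16$, together with Remark \ref{interp}, gives \eqref{Gdef} near $p$. This proves the claim.

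The assumption on $p$ holds at every regular Lebesgue density point of $M_0\cap N_0$, and in particular at every regular point in $G$. This gives the first and last assertions. If the second failed, there would be a small geodesic ball in $G$ with a regular boundary point $p\notin G$. The claim applies to this $p$, a contradiction.
\end{proof}

For the rest of the section, $(0,0)$ is a singular point of $\cM$ with noncompact model $\Sigma$.

\subsection{Rate of convergence along an end}

\begin{proposition}\label{end}
Suppose that a component $E$ of $M_0\cap B(0,r_0)\setminus\{0\}$ lies in $G$. If $R$ is large and $r$ is small, then for every $\eta\in(0,1/4)$ and all sufficiently small $t$,
\[
|u|+|\nabla u|\leq\exp(-t^{-1/5})\qquad\text{on }\cE_{R,r}\cap\{t^{1/2-\eta}\leq|x|\leq r/4\}.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{smooth} and Theorem \ref{graphical} (Graphicality along an end), we can choose $R$ and $r$ so that \eqref{graph_eq} holds on $\cE$ with $\ell=\sigma$ and $\varepsilon$ small. We also arrange that $|J||A|\leq1/4$ there. Compact subsets of $E$ lie in $G$. So there is $\delta\in(0,1]$ with $|u|+|\nabla u|\leq e^{-\delta/t}$ on $\cE\cap\{|x|\geq r/2\}$ for small $t$. In \eqref{weight} take this $\delta$ and
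\[
b=|x|^{3/2}=f^{3/4},\qquad\rho=s^{1/2-\eta/2},\qquad\Omega=\cE\cap\{|x|>\rho,\ 0<t<s\}.
\]
For small $s$ we have $s^{1-\eta/2}\leq\sigma^2\leq2|x|^2$ on $\Omega$. This gives \eqref{C0} and $s|A|^2\leq Cs^{\eta/2}$. Hence $\Hess f=2g-2(J+2tH)A\geq g$, and
\[
\Hess b=\tfrac34f^{-1/4}\Big(\Hess f-\frac{df\otimes df}{4f}\Big)\geq0 .
\]
This proves \eqref{C1}. By \eqref{ident} and Proposition \ref{structure}(3),(4),
\[
|b_t|\leq C\sigma^{-2}b,\qquad|b_{tt}|\leq C\sigma^{-4}b,\qquad|\nabla b_t|+|\nabla\Delta b|\leq C\sigma^{-2}|\nabla b| .
\]
Since also $b\geq s^{3/4}$, it follows that
\[
\mathcal R+Z\leq C\big(s^{\eta/2}+\delta^{-1}s^{1/4}\big)\Big(\frac{\delta b}{s^3}+\frac{|\nabla\psi|^2}s\Big).
\]
So \eqref{C2} follows from \eqref{Whb} when $s$ is small. For each fixed $s$ we have $u=O(t)$ on $\Omega$, again because $E\subseteq G$.

Apply Lemma \ref{final_data} with $b_0=(2\rho)^{3/2}$ and a radial cutoff on $\cE$ that equals $1$ for $2\rho\leq|x|\leq r/2$. As $b_0/s\geq s^{-1/4-3\eta/4}$, we obtain, for small $s$,
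\[
\iint_{\cE\cap\{8\rho\leq|x|\leq r/2,\ t\leq s/2\}}u^2\leq\exp(-s^{-1/4}).
\]
Now take $s=4t$ and use Remark \ref{interp}.
\end{proof}

\subsection{Rate of convergence at the core shrinker scale}
The next lemma moves smallness across a region of size $s^{1/2-\eta}$ during a time interval of length comparable to $s$. It uses no information at $t=0$.

\begin{lemma}[Lateral propagation]\label{lateral}
Let $F\in C^\infty(\R^{n+1})$ equal either $\log|y|$ or $-\log|y|$ outside a compact set, and put $\zeta=F(x/\sqrt t)$. Given $c_0>0$ and $\beta\in(0,1)$, there is $\eta\in(0,1/4)$ such that the following holds for all small $s$, with $\varrho=s^{-\eta}$.

Let $\Omega$ be an open subset of $\cM\cap\{s<t<4s,\ |y|<\varrho\}$ on which $|\nabla\zeta|\geq c_0/(|x|+\sqrt t)$, $|u|+|\nabla u|\leq1$, and \eqref{C0} holds with $\theta=t$ and $c=1$. Let $\chi_1$ be a cutoff on $\cM\cap\{s<t<4s\}$, supported in $\Omega$, with $|L\chi_1|+|\nabla\chi_1|\leq s^{-C}$. Let $\zeta_0\geq-\log\varrho$, and suppose that wherever $\chi_1$ is not locally constant, either $\zeta\leq\zeta_0$ or $|u|+|\nabla u|\leq\exp(-t^{-\beta})$. Then
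\[
\iint_{\{\chi_1=1,\ \zeta\geq\zeta_0+1/2,\ 2s\leq t\leq3s\}}u^2\leq\exp(-s^{-\beta/4}).
\]
\end{lemma}

\begin{proof}
Rescale parabolically so that the time interval becomes $(1,4)$. This changes the bounds on $u$ and the final integral only by powers of $s$. Put $d=(1+|x|^2)^{1/2}\leq3\varrho$. By \eqref{typeI}, Proposition \ref{structure}(3) and the hypothesis,
\[
|\Hess\zeta|\leq C_1d^{-2},\qquad|\nabla\zeta|\geq c_1d^{-1},\qquad|\zeta|\leq C+\log\varrho,
\]
with constants independent of $\eta$ and $s$. Fix $\mu\geq2$ with $4\mu c_1^2\geq9C_1+1$. Let $\omega(t)$ be smooth, equal to $0$ on $[2,3]$ and to $1$ outside $(3/2,7/2)$. Take
\[
\lambda=s^{-\beta/2},\qquad\varphi=e^{\mu\zeta},\qquad\psi=\lambda\varphi-\lambda\varrho^{\mu+1}\omega(t),\qquad m=5C_1\lambda\mu\varphi d^{-2}.
\]
For small $s$ we have $\varrho^{-\mu-1}\leq\varphi\leq\varrho^{\mu+1}$. From $\Hess\psi=\lambda\mu\varphi(\Hess\zeta+\mu\nabla\zeta\otimes\nabla\zeta)$ we get
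\begin{gather*}
mg+4\Hess\psi\geq C_1\lambda\mu\varphi d^{-2}g\geq\lambda\varrho^{-P}g,\\
4\Hess\psi(\nabla\psi,\nabla\psi)-m|\nabla\psi|^2\geq\lambda\mu\varphi d^{-2}|\nabla\psi|^2\geq\lambda^3\varrho^{-P},
\end{gather*}
for an exponent $P\geq\mu+1$ that depends only on $\mu$. The other terms in \eqref{W}, and the right-hand side of \eqref{C2}, are at most quadratic in $\lambda$. By \eqref{typeI}, their sum is at most $\lambda^2\varrho^P$ in absolute value, after increasing $P$. Choose $\eta=\beta/(8P)$, so that $\varrho^P=\lambda^{1/4}$. Then \eqref{C1} and \eqref{C2} hold for small $s$.

Apply \eqref{carl} to $\chi_1\chi_2(t)$, where $\chi_2\in C_c^\infty(1,4)$ equals $1$ on $[3/2,7/2]$. Where $\chi_2'\neq0$ we have $\psi\leq0$. Where $u$ is assumed small, the factor $e^\psi\leq\exp(\lambda^{5/4})=\exp(s^{-5\beta/8})$ is outweighed by $\exp(-(4s)^{-\beta})$. So the right-hand side of \eqref{carl} is at most $s^{-C}\exp(2\lambda e^{\mu\zeta_0})$. On the domain in the statement,
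\[
\psi-\lambda e^{\mu\zeta_0}\geq\lambda e^{\mu\zeta_0}(e^{\mu/2}-1)\geq\lambda\varrho^{-\mu}\geq s^{-3\beta/8},
\]
and the lemma follows.
\end{proof}

\begin{proposition}[From an end to the core]\label{inward}
Under the assumption of Proposition \ref{end}, there are $\beta>0$ and an open ball $U$ meeting $\Sigma$ such that, for all small $t$,
\begin{equation}\label{piece}
\dist(x,N_t)\leq\exp(-t^{-\beta})\qquad\text{for all }x\in M_t\cap\sqrt t\,U .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lateral} with exponent $1/5$, with $F=\log|y|$ for $|y|\geq1$, and with $\Omega=\cE\cap\{s<t<4s,\ |y|<\varrho\}$. The gradient bound is Proposition \ref{structure}(4), and \eqref{C0} follows from \eqref{graph_eq}. On $\cE$, let $\chi_1$ be a function of $|y|$ equal to $1$ on $[2R,\varrho/2]$, and let $\zeta_0=\log(2R)$. The smallness required for $\varrho/2\leq|y|\leq\varrho$ is Proposition \ref{end}, with $\eta/2$ in place of $\eta$. By Remark \ref{interp},
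\[
|u|\leq\exp(-t^{-1/21})\qquad\text{on }\cE\cap\{5R<|y|<8R\}
\]
for small $t$. The components of $(M_t/\sqrt t)\cap\{5R<|y|<8R\}$ vary continuously with $t$, and converge to those of $\Sigma\cap\{5R<|y|<8R\}$. At least one of them comes from $\cE$ for all small $t$. Let $U$ be a small ball centred on its limit.
\end{proof}

\subsection{Rate of convergence in a full neighbourhood}

\begin{theorem}[Continuation across a singular point]\label{across}
If \eqref{piece} holds for some $\beta>0$ and some open ball $U$ meeting $\Sigma$, then $0\in G$.
\end{theorem}

\begin{proof}
\emph{Step 1: the two singularities have the same model.} By \eqref{piece}, $(0,0)\in\cN$, and the shrinker of every tangent flow of $\cN$ there contains $\Sigma\cap U$. It therefore equals $\Sigma$, so $N_t/\sqrt t\to\Sigma$. If $\Sigma$ is a cylinder, \eqref{piece} also shows that the polynomials $q$ in the normal forms \eqref{normal} of the two flows agree on an open set. Hence they are equal, and the singularity of $\cN$ is nondegenerate. By Lemma \ref{blowup}, for every $\varepsilon>0$ the flow $\cN$ is $\varepsilon$-graphical at scale $\sigma$ over a punctured neighbourhood of $(0,0)$ in $\cM$. So for any given $c$, condition \eqref{C0} holds with $\theta=t$ in a small enough neighbourhood. After shrinking $U$ and decreasing $\beta$, interpolation gives $|u|+|\nabla u|\leq\exp(-t^{-\beta})$ for $y\in U$. We may assume $\beta<1$.

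\medskip
\emph{Step 2: crossing the core.} Choose balls $U_1\Subset U_2\Subset U$ meeting $\Sigma$. The function $-\log|y|$ has no critical points on $\Sigma$ outside a compact set. Modify it on a compact set to obtain a Morse function on $\Sigma$. Since $\Sigma$ is connected, a compactly supported diffeomorphism moves the finitely many critical points into $U_1$. Extend the resulting function to $F\in C^\infty(\R^{n+1})$, equal to $-\log|y|$ outside a compact set.

By the convergence $M_t/\sqrt t\to\Sigma$ and Proposition \ref{structure}(4), the gradient hypothesis of Lemma \ref{lateral} holds on $\{y\notin\overline{U_1},\ |x|\leq r_0\}$ for small $t$, with a fixed $c_0$. Let $\chi_1(y)$ be supported in $B(0,\varrho)\setminus\overline{U_1}$ and equal to $1$ on $B(0,\varrho/2)\setminus U_2$. Let $\zeta_0=-\log(\varrho/2)$, so that $\zeta\geq\zeta_0+1/2$ for $|y|\leq\varrho/4$. Lemma \ref{lateral}, the bound already known in $U$, and Remark \ref{interp} give $\eta>0$ such that, for small $t$,
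\begin{equation}\label{meso}
|u|\leq\exp(-t^{-\beta/5})\qquad\text{on }M_t\cap B(0,t^{1/2-\eta/2}).
\end{equation}

\medskip
\emph{Step 3: a Gaussian weight on a ball of fixed size.} Fix $0<\kappa<\min\{\beta/5,\eta\}$. For $\alpha\geq1$ take
\[
\psi=\alpha t^{-\kappa}-\frac{|x|^2}{8t},\qquad m=\frac{1+\kappa/2}t,\qquad\theta=t,\qquad c=\frac\kappa4 .
\]
By \eqref{ident},
\[
t(mg+4\Hess\psi-2HA)=\tfrac\kappa2g+JA,
\]
so \eqref{C1} holds near $(0,0)$ by Proposition \ref{structure}(2). Next, $X=\partial_t+\frac1{2t}x^\top\cdot\nabla$, and a direct computation gives
\[
Xf=\frac{f-J\ip x\nu}t,\qquad Q=-\frac{f+J^2}{16t^2}+\frac{H^2}4+\alpha\kappa t^{-1-\kappa}.
\]
Therefore
\[
W=\frac{\kappa f-2J\ip x\nu}{32t^3}+\frac{\alpha\kappa^2}2t^{-2-\kappa}+(X+m)\Big(\frac{J^2}{16t^2}-\frac{H^2}4\Big).
\]
By Proposition \ref{structure}(2), $|J|+t|XJ|=o(|x|+\sqrt t)$. So the terms containing $J$ are $o(1)(f+t)t^{-3}$. By \eqref{typeI}, $|(X+m)H^2|\leq Ct^{-2}+C|x|t^{-5/2}$. Near $(0,0)$ we thus have
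\[
W\geq\frac{\kappa f}{64t^3}+\frac{\kappa^2}2t^{-2-\kappa}-Ct^{-2}.
\]
On the other hand $|\nabla\psi|^2\leq f/(16t^2)$, and $Z\leq Ct^{-2}$ by Proposition \ref{structure}(3). Hence \eqref{C0}--\eqref{C2} hold on a set $\{|x|<r,\ 0<t<t_2\}$ that does not depend on $\alpha$.

By \eqref{meso} and the choice of $\kappa$, for each fixed $\alpha$ the function $e^\psi u$ tends to zero uniformly, faster than any power of $t$. So no cutoff is needed at $t=0$ in \eqref{carl}. Take a product cutoff that equals $1$ on $\{|x|\leq r/2,\ t\leq t_2/2\}$. With constants independent of $\alpha$, we obtain
\begin{align*}
\iint_{\{|x|\leq r/2,\ t\leq t_2/2\}}e^{2\psi}u^2&\leq Ce^{C\alpha}+C\sup_{t>0}\,\exp\Big(2\alpha t^{-\kappa}-\frac{r^2}{32t}\Big)\\
&\leq C\exp\big(C_2\alpha^{1/(1-\kappa)}\big).
\end{align*}
Fix $\gamma\in(0,r^2/4)$ so small that $C_2\gamma^{1/(1-\kappa)}\leq\gamma/4$. For small $s$ choose $\alpha=\gamma s^{\kappa-1}$. The right-hand side is then at most $Ce^{\gamma/(4s)}$. For $s\leq t\leq2s$ and $|x|^2\leq\gamma$ we have $2\psi\geq3\gamma/(4s)$. Consequently
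\[
\int_s^{2s}\!\!\int_{M_t\cap B(0,\sqrt\gamma)}u^2\leq Ce^{-\gamma/(2s)} .
\]
By Remark \ref{interp}, \eqref{Gdef} holds near $(0,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate} (Rate of convergence)]
By Proposition \ref{smooth}, it remains to rule out a singular point $p\in\overline G\setminus G$. Take $p=0$. Its model is noncompact, as the compact singularities have been deleted. The set $G$ meets some component of $M_0\cap B(0,r_0)\setminus\{0\}$, and contains that component by Proposition \ref{smooth}. Proposition \ref{inward} and Theorem \ref{across} give $p\in G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core_thm} (Uniqueness from a piece of the core)]
Take $T=t_0$. By Theorem \ref{across}, $p\in G$, so $M^2_{t_0}$ contains a neighbourhood of $p$ in $M^1_{t_0}$. By Lemma \ref{blowup}, this neighbourhood has positive $\cH^n$-measure. Theorem \ref{main} completes the proof.
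\end{proof}

\begin{thebibliography}{CCMS}

\bibitem[BK]{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[CCMS]{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024).

\bibitem[CHH]{CHH} K. Choi, R. Haslhofer and O. Hershkovits, \emph{Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness}, Acta Math. 228 (2022).

\bibitem[CS]{CS} O. Chodosh and F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. 170 (2021).

\bibitem[DH]{DH} J. M. Daniels-Holgate and O. Hershkovits, \emph{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, arXiv:2507.16805.

\bibitem[DH2]{DH2} J. M. Daniels-Holgate and O. Hershkovits, \emph{How close is too close for singular mean curvature flows?}, arXiv:2503.11522.

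\bibitem[DHS]{DHS} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem[EF]{EF} L. Escauriaza and F. J. Fern\'andez, \emph{Unique continuation for parabolic operators}, Ark. Mat. 41 (2003).

\bibitem[ESS]{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, \emph{Backward uniqueness for parabolic equations}, Arch. Ration. Mech. Anal. 169 (2003).

\bibitem[Fr]{Fr} A. Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. 7 (1958).

\bibitem[FI]{FI} A. Fursikov and O. Imanuvilov, \emph{Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem[HV]{HV} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Blow-up behaviour of one-dimensional semilinear parabolic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).

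\bibitem[HW]{HW} O. Hershkovits and B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. 73 (2020).

\bibitem[Hua]{Hua} H. Huang, \emph{Backwards uniqueness of the mean curvature flow}, Geom. Dedicata 203 (2019).

\bibitem[Hui]{Hui} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem[Kot]{Kot} B. Kotschwar, \emph{A short proof of backward uniqueness for some geometric evolution equations}, Internat. J. Math. 27 (2016).

\bibitem[LP]{LP} M. Lees and M. H. Protter, \emph{Unique continuation for parabolic differential equations and inequalities}, Duke Math. J. 28 (1961).

\bibitem[Po]{Po} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).

\bibitem[SW]{SW} F. Schulze and B. White, \emph{A local regularity theorem for mean curvature flow with triple edges}, J. Reine Angew. Math. 758 (2020).

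\bibitem[SWX]{SWX} A. Sun, Z. Wang and J. Xue, \emph{Passing through nondegenerate singularities in mean curvature flows}, arXiv:2501.16678.

\bibitem[SX]{SX} A. Sun and J. Xue, \emph{Generic mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy}, arXiv:2210.00419.

\bibitem[Wa]{Wa} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically conical ends}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Wa2]{Wa2} L. Wang, \emph{Asymptotic structure of self-shrinkers}, arXiv:1610.04904.

\bibitem[Wh]{Wh} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\bibitem[Wh2]{Wh2} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009).

\end{thebibliography}

\end{document}
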